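\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{center}
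{\LARGE\bf Hypercomplex manifolds of Fujiki class $\mathcal C$\\[2mm] are hyperk\"ahler}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.}
A compact complex manifold is of {\bf Fujiki class $\mathcal C$} if it is bimeromorphic to a compact K\"ahler manifold. We prove that every hypercomplex structure on such a manifold is hyperk\"ahler. Pipitone Federico and Verbitsky proved this for complex tori. The hyperk\"ahler metric is found by maximizing the volume of big $(1,1)$-classes. Together with a theorem of Liu and Shen, the result shows that being hyperk\"ahler is invariant under arbitrary, not necessarily small, deformations of a compact hypercomplex manifold. An example shows that class $\mathcal C$ cannot be replaced by the $\p\bp$-lemma.
\end{quote}

\tableofcontents

\section{Introduction}

All manifolds in this paper are connected. A {\bf hypercomplex structure} on a manifold $M$ of real dimension $4n$ is a triple of integrable complex structures with $IJ=-JI=K$. Exactly one torsion-free connection makes $I,J,K$ parallel; it is called the {\bf Obata connection} (\cite{Ob}). The structure is {\bf hyperk\"ahler} if some Riemannian metric is K\"ahler for all of $I,J,K$. This happens precisely when the Obata connection preserves a metric.

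Let $M$ be compact, with $(M,I)$ of K\"ahler type. Verbitsky showed in \cite{V2} that $I$ is then part of some hyperk\"ahler triple $(I,J',K')$. He called the original triple {\bf exotic} if it is not itself hyperk\"ahler, and conjectured that this never happens. In real dimension four the conjecture follows from Boyer's classification (\cite{Boy}). Pipitone Federico and Verbitsky proved it when $(M,I)$ is a complex torus (\cite{PV}), using twistor spaces and flat affine geometry.

Here we remove the assumption that $(M,I)$ is a torus, and also the assumption that it is K\"ahler.

\begin{theorem}\label{main}
Let $(M,I,J,K)$ be a compact hypercomplex manifold. If $(M,I)$ is of Fujiki class $\mathcal C$, then $(I,J,K)$ is hyperk\"ahler.
\end{theorem}

\noindent{\bf Proof:} Subsection \ref{sub-end}. \qed

\medskip

The converse is obvious, and Verbitsky's conjecture is a special case. The theorem also says that a non-K\"ahler manifold of class $\mathcal C$ has no hypercomplex structure at all. This applies, for instance, to the non-K\"ahler holomorphically symplectic manifolds obtained from hyperk\"ahler ones by Mukai flops (\cite{Yo}).

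The tools of \cite{V2,PV} are not directly available in class $\mathcal C$. There is no smooth Ricci-flat K\"ahler metric to start from, and no evident HKT metric. Moreover, class $\mathcal C$ is not open under deformations (\cite{Cam}), so the hypothesis does not automatically pass to nearby fibres of the twistor family.

Liu and Shen recently proved that deformations in the large of K\"ahler manifolds with $c_1=0$ are of class $\mathcal C$ (\cite{LS}; see also \cite{Li}). Thus Theorem \ref{main} has the following consequence.

\begin{theorem}\label{deform}
Let $(M,I,J,K)$ be a compact hypercomplex manifold. Assume one of the following.
\begin{description}
\item[(i)] $(M,I)$ is a fibre of a proper holomorphic submersion, with connected base and fibres, which has a K\"ahler fibre.
\item[(ii)] $(I,J,K)$ is joined to a hyperk\"ahler structure by a path of hypercomplex structures, continuous in the $C^\infty$-topology.
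\end{description}
Then $(I,J,K)$ is hyperk\"ahler.
\end{theorem}

\noindent{\bf Proof:} Subsection \ref{sub-def}. \qed

\medskip

Manifolds of class $\mathcal C$ satisfy the $\p\bp$-lemma, and one could hope that this is all that Theorem \ref{main} requires. This is false.

\begin{theorem}\label{example}
For every $n\geq 3$ there is a compact hypercomplex manifold of real dimension $4n$ which is not hyperk\"ahler, although $(M,I)$ satisfies the $\p\bp$-lemma.
\end{theorem}

\noindent{\bf Proof:} Subsection \ref{sub-ex}. \qed

\medskip

We do not decide whether a hypercomplex manifold which is merely diffeomorphic to a torus, or to another compact hyperk\"ahler manifold, has to be hyperk\"ahler.

Theorem \ref{main} is proved as follows. In Section \ref{sec-C} we find a parallel holomorphic volume form and attach to each real $(1,1)$-class $\alpha$ a holomorphic $2$-form $\sigma_\alpha$. Its Pfaffian is a constant. In Section \ref{sec-main} we show that big classes satisfy
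\[
\vol(\alpha)\leq|\Pf\sigma_\alpha|^2,
\]
and that equality produces a hyperk\"ahler metric. The opposite inequality holds for a class of maximal volume among those of a given mass. To see this we use singular Ricci-flat metrics in big classes (Section \ref{sec-big}) and Tosatti's theorem on the differentiability of the volume (\cite{To}).

\section{Hypercomplex manifolds}

Let $(M,I,J,K)$ be hypercomplex, with Obata connection $\nabla$, and put $N:=2n=\dim_\C M$. Hodge types refer to $I$, and $dd^c=\ii\p\bp$. The material of this section is mostly standard (\cite{V1,V2}); we spell it out to fix the conventions.

\subsection{The Obata connection and the operator $\p_J$}

The formula $jx:=J\bar x$ defines a parallel antilinear endomorphism of $T^{1,0}M$ with $j^2=-1$. For a $(p,0)$-form $\xi$, put
\[
\xi^\dagger(x_1,\dots,x_p):=\overline{\xi(jx_1,\dots,jx_p)},\qquad
\p_J\xi:=-\sum_a e^a\wedge\nabla_{Je_a}\xi .
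\]
Here $e_a$ is a frame of $T^{1,0}M$ and $e^a$ is the dual frame. Up to sign, $\p_J$ is the operator $J^{-1}\bp J$ of \cite{V1}. One has
\begin{equation}\label{dJ}
\p_J^2=0,\quad \p\p_J=-\p_J\p,\quad (\p_J\xi)^\dagger=\p\xi^\dagger,\quad(\p\xi)^\dagger=-\p_J\xi^\dagger .
\end{equation}
In particular, $(\p\p_Ju)^\dagger=\p\p_J\bar u$ for a function $u$. Since $\nabla^{0,1}=\bp$ on $(p,0)$-forms, {\em holomorphic forms are $\p_J$-closed}. We also recall that the curvature of $\nabla$ has type $(1,1)$ for each of $I,J,K$.

\begin{definition}
A $(2,0)$-form $\Omega$ is {\bf $J$-real} if $\Omega^\dagger=\Omega$, that is, if $\Omega(x,jy)$ is a Hermitian form. It is {\bf positive} if this form is positive definite. An {\bf HKT form} is a positive form with $\p\Omega=0$. A {\bf positive $(N,0)$-form} is the $n$-th power of a positive $(2,0)$-form. For any $(2,0)$-form $\xi$ we write $\re_J\xi:=\frac12(\xi+\xi^\dagger)$.
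\end{definition}

Positive $(2,0)$-forms correspond to quaternionic Hermitian metrics. If $\Omega$ is positive and $\xi$ is $J$-real, then at each point there is a basis with $e_{2a}=je_{2a-1}$ in which
\begin{equation}\label{normal}
\Omega=\sum_{a=1}^n e^{2a-1}\wedge e^{2a},\qquad \xi=\sum_{a=1}^n b_a\,e^{2a-1}\wedge e^{2a},\quad b_a\in\R .
\end{equation}
Norms of forms are always normalized so that the monomials in a unitary coframe are orthonormal. For a $(1,0)$-form $\gamma$ and a $(2,0)$-form $\xi$ with $\xi\wedge\Omega^{n-1}=0$, we have
\begin{equation}\label{HR}
n\,\gamma^\dagger\wedge\gamma\wedge\Omega^{n-1}=|\gamma|^2\,\Omega^n,\qquad
n(n-1)\,\xi\wedge\xi^\dagger\wedge\Omega^{n-2}=-|\xi|^2\,\Omega^n .
\end{equation}
The second identity, where $n\geq2$, follows by applying \eqref{normal} to the $J$-real and $J$-imaginary parts of $\xi$.

\subsection{Forms of type $(1,1)$ and of type $(2,0)$}

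Define parallel $\C$-linear maps $q:\Lambda^{1,1}\to\Lambda^{2,0}$ and $r:\Lambda^{2,0}\to\Lambda^{1,1}$ by
\[
q\theta(x,y):=\tfrac{\sqrt{-1}}{2}\big(\theta(x,Jy)+\theta(Jx,y)\big),\qquad
r\xi(x,\bar y):=\ii\,\xi(x,jy),
\]
where $x,y\in T^{1,0}M$. Writing $J\theta:=\theta(J\cdot,J\cdot)$, one checks that
\[
qr\xi=\xi,\qquad rq\theta=\tfrac12(\theta-J\theta),\qquad q\bar\theta=(q\theta)^\dagger .
\]
Both maps preserve positivity. Since $\nabla$ is torsion-free, for a $(1,0)$-form $\gamma$ and a function $u$ we have
\begin{equation}\label{qd}
q(\bp\gamma)=-\tfrac{\sqrt{-1}}2\,\p_J\gamma,\qquad q(dd^cu)=\tfrac12\,\p\p_Ju .
\end{equation}
Therefore $q\theta$ is $\p$-closed and $\p_J$-closed whenever $d\theta=0$. If $\sigma$ is a holomorphic $2$-form, then $\nabla^{0,1}(r\sigma)=0$, and hence $\bp(r\sigma)=0$.

\begin{remark}\label{trace}
Let $\Omega$ be positive. Then $r\Omega$ is the form $\omega_I$ of the corresponding metric, and $\Omega$ is a constant multiple of $\omega_J+\ii\omega_K$. So this metric is hyperk\"ahler if $\Omega$ and $r\Omega$ are both closed.

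The $r\Omega$-trace of a $J$-invariant $(1,1)$-form is zero. Hence $\tr_{r\Omega}\theta$ depends only on $q\theta$, and
\[
n\,\p\p_Ju\wedge\Omega^{n-1}=(\tr_{r\Omega}dd^cu)\,\Omega^n .
\]
This is an elliptic operator. On a compact manifold its kernel consists of constants, by the maximum principle.
\end{remark}

\subsection{Pfaffians and determinants}

Fix a positive $(N,0)$-form $\Phi$. The {\bf Pfaffian} of a $(2,0)$-form is defined by $\xi^n=n!\Pf(\xi)\,\Phi$. For a $(1,1)$-form $\theta$, let $\det\theta$ be the determinant of the matrix $-\ii\theta(e_a,\bar e_b)$ in a frame with $\Phi(e_1,\dots,e_N)=1$. Then
\[
\theta^N=\det\theta\cdot\mu,
\]
where $\mu$ is a universal positive multiple of $\Phi\wedge\bar\Phi$. For positive $\Omega$ one has $\det(r\Omega)=\Pf(\Omega)^2$.

\begin{lemma}\label{linear}
Let $\theta$ be a positive definite $(1,1)$-form and $\xi$ a $(2,0)$-form.
\begin{description}
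\item[(i)] $\det\theta\leq\Pf(q\theta)^2$, with equality only if $\theta=rq\theta$.
\item[(ii)] If $\re_J\xi$ is positive, then $\Pf(\re_J\xi)\leq|\Pf\xi|$, with equality only if $\xi$ is $J$-real.
\item[(iii)] $|\xi|^2_\theta\geq n\big(|\Pf\xi|^2/\det\theta\big)^{1/n}$.
\item[(iv)] $n\,r\xi\wedge\theta^{N-1}=\langle\xi,q\theta\rangle_\theta\,\theta^N$.
\end{description}
\end{lemma}

\begin{proof}
The forms $\theta$ and $-J\theta$ are positive and have the same determinant, and their average is $rq\theta$. So (i) follows from the strict concavity of $\log\det$. For (ii), diagonalize the $J$-imaginary part of $\xi$ with respect to $\re_J\xi$ as in \eqref{normal}. This gives $\Pf\xi=\Pf(\re_J\xi)\prod_a(1+\ii b_a)$.

In a suitable $\theta$-unitary frame, $\xi=\sum z_a\, e^{2a-1}\wedge e^{2a}$ with $z_a\in\C$. Then $\prod|z_a|^2=|\Pf\xi|^2/\det\theta$, and (iii) is the inequality between the arithmetic and geometric means.

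For (iv), write $je_a=\sum_b j_{ba}e_b$ in a $\theta$-unitary frame. Then $q\theta(e_a,e_b)=\frac12(\bar j_{ba}-\bar j_{ab})$, and so
$\tr_\theta(r\xi)=\sum_{a,b}\xi(e_a,e_b)\,j_{ba}=2\langle\xi,q\theta\rangle_\theta$.
\end{proof}

\section{Hypercomplex manifolds of class $\mathcal C$}\label{sec-C}

In this section $M$ is compact and $(M,I)$ is of class $\mathcal C$. Fix a bimeromorphic morphism $\nu:Y\to(M,I)$ from a compact K\"ahler manifold $(Y,\beta)$. Let $E$ be the divisor of its Jacobian. We identify $Y\setminus E$ with the Zariski open set $U_0:=M\setminus\nu(E)$.

The manifold $(M,I)$ satisfies the $\p\bp$-lemma and has a Hodge decomposition (\cite{DGMS}). In particular:
\begin{itemize}
\item holomorphic forms are closed;
\item a $\p$-closed $(p,0)$-form is uniquely a sum of a holomorphic form and a $\p$-exact form;
\item a $\bp$-closed $(1,1)$-form is a sum of a closed form and a $\bp$-exact form.
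\end{itemize}

\subsection{An HKT form on a Zariski open set}

It was observed in \cite{V2} that a K\"ahler form gives rise to an HKT form. We apply this to a K\"ahler form of Poincar\'e type.

\begin{lemma}\label{complete}
Let $\Omega_0$ be a positive $(2,0)$-form and $\Phi$ a positive $(N,0)$-form on $M$. There is an HKT form $\Omega\geq\Omega_0$ on $U_0$ with $\int_{U_0}\Omega^n\wedge\bar\Phi<\infty$. Moreover, there are functions $\chi_k\in C^\infty_c(U_0)$ with $0\leq\chi_k\leq1$, such that $\chi_k\to1$ pointwise and $\sup|d\chi_k|_\Omega\to0$.
\end{lemma}

\begin{proof}
Let $s$ be a section of $\mathcal O(E)$ defining $E$. Choose a metric with $\log|s|^2\leq-1$, and put $\rho:=\log(-\log|s|^2)$. For large $C$, the form $\omega:=C\beta-dd^c\rho$ satisfies
\[
\omega\geq r\Omega_0+\beta+\ii\p\rho\wedge\bp\rho\quad\text{on }U_0 .
\]
Then $\Omega:=q\omega$ is an HKT form, $\Omega\geq\Omega_0$, and $|d\rho|_\Omega$ is bounded. Take $\chi_k:=\chi(\rho/k)$ for a fixed cutoff function $\chi$.

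Up to a constant, $(q\omega)^n$ is the pullback of $\omega^n$ by the linear map $x\mapsto x+Jx$. Hence $\Omega^n\wedge\bar\Phi=\omega^n\wedge\Theta$ for an $(n,n)$-form $\Theta$ which is smooth on all of $M$. This is bounded by a multiple of $\omega^n\wedge\beta^n$. The latter has finite mass, because $\omega$ extends to a closed positive current on $Y$ and non-pluripolar products have finite mass (Subsection \ref{sub-vol}).
\end{proof}

In the next two proofs, norms are taken with respect to $\Omega$ and the measure $\Omega^n\wedge\bar\Phi$. Forms which are smooth on $M$ are then bounded and square integrable.

\subsection{Triviality of the canonical bundle}

\begin{proposition}\label{SL}
There is a $\nabla$-parallel positive $(N,0)$-form on $M$.
\end{proposition}

\begin{proof}
Take any positive $\Phi$. Since $\dagger$ is parallel, $\nabla\Phi=\vartheta\otimes\Phi$ for a real $1$-form $\vartheta$. The curvature $d\vartheta$ is of type $(1,1)$ and $J$-invariant. By the $\p\bp$-lemma $d\vartheta=dd^cf$, and \eqref{qd} gives $\p\p_Jf=0$. So $f$ is constant, and $\vartheta$ is closed. Multiplying $\Phi$ by a positive function changes $\vartheta$ by an arbitrary exact form. We may thus assume that $\vartheta=\tau+\bar\tau$ with $\tau$ holomorphic.

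Now $\p\bar\Phi=\tau\wedge\bar\Phi$ and $\p\tau^\dagger=(\p_J\tau)^\dagger=0$. By \eqref{HR},
\[
d\big(\tau^\dagger\wedge\Omega^{n-1}\wedge\bar\Phi\big)=-\tfrac1n|\tau|^2\,\Omega^n\wedge\bar\Phi\quad\text{on }U_0 .
\]
Multiply by $\chi_k$, integrate by parts and let $k\to\infty$. We obtain $\tau=0$.
\end{proof}

From now on $\Phi$ is parallel, hence holomorphic, and is normalized by $\int_M\mu=1$. If $\zeta$ is a compactly supported $(N-1,0)$-form, then $\int\p\zeta\wedge\bar\Phi=0$ by Stokes' theorem. By \eqref{dJ}, also $\int\p_J\zeta\wedge\bar\Phi=0$.

\subsection{The $\p\p_J$-lemma}

For compact HKT manifolds with parallel $\Phi$, the following statement is known (\cite{V1,GLV}). We need an $L^2$-version of the argument.

\begin{proposition}\label{ddJ}
Let $\gamma$ be a smooth $(1,0)$-form on $M$ with $\p\p_J\gamma=0$. Then both $\p\gamma$ and $\p_J\gamma$ belong to $\p\p_JC^\infty(M,\C)$.
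\end{proposition}

\begin{proof}
By \eqref{dJ}, the claim for $\p_J\gamma$ follows from the claim for $\p\gamma^\dagger$. So we only treat $\p\gamma$.

\step1 Let $w\in C_c^\infty(U_0,\C)$. By \eqref{dJ}, \eqref{HR} and integration by parts,
\[
\|\p w\|^2=-n\int\bar w\,\p\p_Jw\wedge\Omega^{n-1}\wedge\bar\Phi=\|\p_Jw\|^2 .
\]
Since $\Omega\geq\Omega_0$, the first identity in \eqref{HR} shows that the $L^2$-norm of $1$-forms dominates the $L^2$-norm defined by $\Omega_0$. Thus $\|\p_Jw\|$ controls the usual $L^2(M)$-norm of $dw$.

Project $\gamma$ orthogonally to the closure of $\p_JC_c^\infty(U_0,\C)$. By the Poincar\'e inequality on $M$, the projection equals $\p_Ju$ for some $u\in W^{1,2}(M)$. The form $\gamma':=\gamma-\p_Ju$ is square integrable, and for every $w$ as above
\[
\int\p\bar w\wedge\gamma'\wedge\Omega^{n-1}\wedge\bar\Phi=0 .
\]
This says that $\p\gamma'\wedge\Omega^{n-1}=0$ on $U_0$. By Remark \ref{trace} and elliptic regularity, $u$ is smooth on $U_0$.

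\step2 We show that $\xi:=\p\gamma'$ vanishes. For $n=1$ this was proved in Step 1. Let $n\geq 2$. We have $\p_J\xi=0$, hence $\p\xi^\dagger=0$. By \eqref{HR} and integration by parts,
\[
\|\chi_k\xi\|^2=2n(n-1)\int\chi_k\,\p\chi_k\wedge\gamma'\wedge\xi^\dagger\wedge\Omega^{n-2}\wedge\bar\Phi
\leq C\sup|d\chi_k|\cdot\|\gamma'\|\cdot\|\chi_k\xi\| .
\]
Letting $k\to\infty$, we get $\p\gamma=\p\p_Ju$ on $U_0$.

\step3 The complement of $U_0$ is a proper analytic subset, so $C_c^\infty(U_0)$ is dense in $W^{1,2}(M)$. Therefore the elliptic equation $\p\p_Ju\wedge\Omega_0^{n-1}=\p\gamma\wedge\Omega_0^{n-1}$ holds weakly on all of $M$. It follows that $u$ is smooth on $M$, and $\p\gamma=\p\p_Ju$ everywhere.
\end{proof}

\subsection{The holomorphic form attached to a $(1,1)$-class}

We write $\xi\equiv\xi'$ if $\xi-\xi'\in\p\p_JC^\infty(M,\C)$. This relation is preserved by $\re_J$.

By Gauduchon's theorem (\cite{Gau}), any quaternionic Hermitian metric can be conformally rescaled so that its $(1,1)$-form $h$ satisfies $dd^ch^{N-1}=0$. Fix such an $h$, and define the {\bf mass} of a class $\alpha=[\theta]\in H^{1,1}(M,\R)$ by
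\[
m(\alpha):=\int_M\theta\wedge h^{N-1}.
\]

\begin{proposition}\label{sigma}
Let $\alpha\in H^{1,1}(M,\R)$.
\begin{description}
\item[(i)] There is a unique holomorphic $2$-form $\sigma_\alpha$ such that $q\theta\equiv\sigma_\alpha$ for all smooth real closed $(1,1)$-forms $\theta\in\alpha$.
\item[(ii)] Some such $\theta$ satisfies $q\theta=\re_J\sigma_\alpha$.
\item[(iii)] There are a closed $(1,1)$-form $\zeta$ and a $(1,0)$-form $\gamma$ with $r\sigma_\alpha=\zeta+\bp\gamma$. The class $\eta:=[\frac12(\zeta+\bar\zeta)]$ satisfies $m(\eta)=m(\alpha)$.
\end{description}
\end{proposition}

\begin{proof}
The form $q\theta$ is $\p$-closed, so $q\theta=\sigma+\p\gamma_0$ for a unique holomorphic $\sigma$. Both $q\theta$ and $\sigma$ are $\p_J$-closed, hence $\p\p_J\gamma_0=0$. By Proposition \ref{ddJ}, $q\theta=\sigma+\p\p_Ju$. By \eqref{qd}, $\sigma$ depends only on $\alpha$. This proves (i). Applying $\re_J$, we see that $\theta-2dd^c\re u$ satisfies (ii).

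The decomposition in (iii) exists because $r\sigma$ is $\bp$-closed. Applying $q$ gives $q\zeta=\sigma+\frac{\sqrt{-1}}2\p_J\gamma$. Since $q\zeta$ and $\sigma$ are $\p$-closed, $\p\p_J\gamma=0$. Proposition \ref{ddJ} now gives $q\zeta\equiv\sigma\equiv q\theta$. Apply $\re_J$ to get $\sigma_\eta=\sigma_\alpha$. Finally, the mass of a class depends only on its holomorphic form, by (ii) and Remark \ref{trace}.
\end{proof}

The function $\Pf\sigma_\alpha$ is holomorphic on $M$, and therefore constant.

\section{Ricci-flat metrics in big classes}\label{sec-big}

This section does not use the hypercomplex structure. Throughout, $(Y,\beta)$ is a compact K\"ahler manifold of dimension $N$, and $\theta_u:=\theta+dd^cu$.

\subsection{Volumes of big classes}\label{sub-vol}

We recall some facts from \cite{Bou,BEGZ}. Closed positive $(1,1)$-currents $T_1,\dots,T_p$ on $Y$ have a {\bf non-pluripolar product} $\langle T_1\cdots T_p\rangle$, which is a closed positive current. If the $T_k$ are smooth on a Zariski open set, it is the extension by zero of their usual product.

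A class $\alpha\in H^{1,1}(Y,\R)$ is {\bf big} if it contains a current $T\geq\eps\beta$ for some $\eps>0$. Let $\theta$ be a smooth form in a big class $\alpha$, and let $V_\theta$ be the largest non-positive $\theta$-plurisubharmonic function. A positive current $\theta_\phi$ has {\bf minimal singularities} if $\phi-V_\theta$ is bounded. The class of $\langle T^p\rangle$ is the same for all $T\in\alpha$ with minimal singularities, and is denoted by $\langle\alpha^p\rangle$.

The {\bf volume} $\vol(\alpha):=\langle\alpha^N\rangle$ is positive. It is the maximum of $\int\langle T^N\rangle$ over all positive $T\in\alpha$. Extended by zero to non-big classes, it is a continuous function on $H^{1,1}(Y,\R)$, homogeneous of degree $N$.

\begin{theorem}\label{known}
Let $\theta$ be a smooth form in a big class $\alpha$.
\begin{description}
\item[(a)] For each $C$ there is $C'$ with the following property. If $\phi$ is $\theta$-plurisubharmonic, $\sup\phi=0$, and $\langle\theta_\phi^N\rangle\leq C\beta^N$ has total mass $\vol(\alpha)$, then $\phi\geq V_\theta-C'$.
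\item[(b)] $\langle\theta_{V_\theta}^N\rangle\leq\mathbf 1_{\{V_\theta=0\}}\,\theta^N$, and $\theta\geq0$ on the set $\{V_\theta=0\}$. In particular, $\vol(\alpha)\leq\int_{\{\theta>0\}}\theta^N$.
\item[(c)] For every $\alpha'\in H^{1,1}(Y,\R)$,
\[
\frac d{dt}\Big|_{t=0}\vol(\alpha+t\alpha')=N\,\alpha'\cdot\langle\alpha^{N-1}\rangle .
\]
In particular, $\alpha\cdot\langle\alpha^{N-1}\rangle=\vol(\alpha)$.
\end{description}
\end{theorem}

\noindent{\bf Proof:} (a) is \cite[Theorem 4.1]{BEGZ}. For (b), see \cite[Theorem 2.6]{DDL}. Part (c) is \cite[Corollary 1.2]{To}; the projective case is in \cite{WN}. \qed

\subsection{Growth of solutions of the Monge--Amp\`ere equation}

Let $s\neq0$ be a holomorphic section of a Hermitian line bundle on $Y$, such that $\mu:=|s|^2\beta^N$ has mass one. Let $\theta$ be a smooth form in a big class $\alpha$.

\begin{definition}
Let $U\subset\{s\neq0\}$ be a non-empty Zariski open set. An {\bf $\eps$-barrier} on $U$ is a quasi-plurisubharmonic function $\psi\leq0$ on $Y$ which is smooth on $U$, equals $-\infty$ on $Y\setminus U$, and satisfies $\theta_\psi\geq\eps\beta$.
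\end{definition}

Barriers exist for suitable $U$ and $\eps>0$. Indeed, by \cite{Dem} the class $\alpha$ contains a K\"ahler current with analytic singularities, and one adds a small multiple of $\log|s|^2$ to its potential.

The current in the next proposition was constructed in \cite{BEGZ}. Regularity on the ample locus for solutions in arbitrary big classes was recently established in \cite{GM,Tr}. We include a proof because we need the exact dependence of the exponent on $\eps$. The proof combines the Aubin--Yau inequality (\cite{Yau}) and Tsuji's barrier method (\cite{Ts}) with a concave regularization of the positive part of the determinant. We claim no originality for these devices; for the last one, compare the work on Morse inequalities in \cite{To}.

\begin{proposition}\label{growth}
Assume that $U$ carries a barrier. Then there is a positive current $T=\theta_\phi$ with minimal singularities, which is a K\"ahler form on $U$ and satisfies $T^N=\vol(\alpha)\,\mu$ there. Moreover, there is a constant $B$ such that for all $\eps>0$ and all $\eps$-barriers $\psi$ on $U$,
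\begin{equation}\label{eq-growth}
\log\tr_\beta T\leq C_\eps-\frac B\eps\,\psi\quad\text{on }U .
\end{equation}
\end{proposition}

\begin{proof}
Rescaling $\beta$ and the metric on the line bundle, we may assume that $\theta+\beta>0$.

\step1 We set up an approximate equation. For $0<\delta<1$, choose a smooth function $f$ on $(0,\infty)$ such that
\begin{itemize}
\item $f(\lambda)=\log(\lambda-1)$ for $\lambda\geq1+\delta$;
\item $\lambda f'(\lambda)$ is non-increasing, and is constant on $(0,1]$;
\item $(\lambda-1)f'(\lambda)\leq1$.
\end{itemize}
It is obtained by smoothly truncating $\lambda/(\lambda-1)$ from above to define $\lambda f'$. Then $f$ is increasing and concave, $\lambda f'\geq1$, and $f(0+)=-\infty$. Also
\begin{equation}\label{fbounds}
\max(\lambda-1,0)\leq e^{f(\lambda)}\leq\max(\lambda-1,\delta).
\end{equation}
We look for a smooth function $u$ and a constant $c$ such that $G:=\theta_u+\beta$ is positive, and its eigenvalues $\lambda_k$ with respect to $\beta$ satisfy
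\begin{equation}\label{approx}
\sum_k f(\lambda_k)=H+c,\qquad H:=\log(|s|^2+\delta).
\end{equation}

The left side is a symmetric, concave, increasing function on the positive orthant. It tends to $-\infty$ at the boundary, and to $+\infty$ when any one $\lambda_k$ tends to $+\infty$. Hence $u=0$ is a $\mathcal C$-subsolution in the sense of Sz\'ekelyhidi, for every right side. In this situation \cite[Theorem 2]{Sz} gives an a priori $C^{2,\kappa}$-bound for $u-\sup u$, for some $\kappa>0$. The constant $c$ is bounded by the maximum principle. So the continuity method, starting from $u=0$, yields a solution of \eqref{approx}.

\step2 We bound $c$ and $u$. From now on constants do not depend on $\delta$. Exponentiating \eqref{approx}, integrating and using \eqref{fbounds}, we get $e^c\leq\int(\theta+2\beta)^N$. On the set where $\theta_u\geq0$, \eqref{fbounds} gives
\[
\theta_u^N\leq e^c(|s|^2+\delta)\,\beta^N\leq C\beta^N .
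\]
By Theorem \ref{known} (b), applied to $\theta_u$, the constant $c$ is also bounded from below.

The function $P:=u+V_{\theta_u}$ is $\theta$-plurisubharmonic with minimal singularities, and $P\leq u$. By Theorem \ref{known} (b), $\langle\theta_P^N\rangle\leq C\,\mathbf 1_{\{P=u\}}\beta^N$. Add a constant to $u$ so that $\sup P=0$. Then $u\geq P\geq V_\theta-C$ by Theorem \ref{known} (a). Moreover, $u\leq0$ on the set $\{P=u\}$, whose measure is at least $\vol(\alpha)/C$. Since $u$ is $(\theta+\beta)$-plurisubharmonic, $\int(\sup u-u)\beta^N\leq C$, and hence $\sup u\leq C$. Thus every barrier $\psi$ satisfies
\begin{equation}\label{C0}
\psi-C\leq V_\theta-C\leq u\leq C .
\end{equation}

\step3 We bound $\tr G:=\tr_\beta G$. Work in normal coordinates for $\beta$ at a point where $G$ is diagonal. Put $a_k:=f'(\lambda_k)$, and let $Lw:=\sum a_kw_{k\bar k}$ be the linearized operator. Let
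\[
c_{kl}:=-\frac{a_k-a_l}{\lambda_k-\lambda_l}\geq0,
\]
understood as $-f''(\lambda_k)$ if $\lambda_k=\lambda_l$. The monotonicity of $\lambda f'(\lambda)$ gives $c_{kl}\geq a_k/\lambda_l$.

Differentiate \eqref{approx} twice and commute derivatives, using $dG=0$. With indices after a comma denoting covariant derivatives for $\beta$, we obtain
\[
L\tr G\geq\tr_\beta dd^cH+\sum_{k,l,m}c_{kl}|G_{k\bar l,m}|^2-C\tr G\sum a_k .
\]
Since $G_{k\bar l,l}=G_{l\bar l,k}$, the Cauchy--Schwarz inequality gives
\[
\sum_{k,l,m}c_{kl}|G_{k\bar l,m}|^2\geq\sum_{k,l}\frac{a_k}{\lambda_l}|G_{l\bar l,k}|^2\geq\sum_k a_k\frac{|\p_k\tr G|^2}{\tr G}.
\]
We also have $dd^cH\geq-C\beta$ and $\sum a_k\geq\sum\lambda_k^{-1}\geq(\tr G)^{-1}$. Therefore
\[
L\log\tr G\geq-B_0\sum a_k ,
\]
where $B_0>0$ does not involve any barrier.

Let $\psi$ be an $\eps$-barrier. Then
\[
L(u-\psi)\leq\sum a_k(\lambda_k-1)-\eps\sum a_k\leq N-\eps\sum a_k .
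\]
Put $B:=B_0+1$ and $A:=B/\eps$. The function $\log\tr G-A(u-\psi)$ attains its maximum at a point of $U$, and at this point $\sum a_k\leq AN$. Suppose that $\delta<1/(AN)$. Since $f'\geq1/\delta$ on $(0,1+\delta]$, at this point all $\lambda_k>1+\delta$, and so $\lambda_k-1=1/a_k\geq1/(AN)$. By \eqref{approx}, $\prod(\lambda_k-1)\leq C$ there. Hence $\tr G\leq C_\eps$ at the maximum point. Together with \eqref{C0}, this gives
\begin{equation}\label{C2}
\log\tr G\leq C_\eps-A\psi\quad\text{on }U .
\end{equation}

\step4 We let $\delta\to0$. On a compact subset of $U$, the $\lambda_k$ are bounded above by \eqref{C2}, and $\prod e^{f(\lambda_k)}$ is bounded away from zero. Hence each $e^{f(\lambda_k)}$ is bounded away from zero. By \eqref{fbounds}, for small $\delta$ so is each $\lambda_k-1$. On this compact set, \eqref{approx} is therefore the equation $\theta_u^N=e^c(|s|^2+\delta)\beta^N$ with $C^{-1}\beta\leq\theta_u\leq C\beta$.

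By the complex Evans--Krylov estimate (\cite{Wa}) and Schauder theory, a subsequence of the solutions converges smoothly on $U$. The limit is bounded above, so it extends to a $\theta$-plurisubharmonic function $\phi$ on $Y$. It has minimal singularities by \eqref{C0}. On $U$, the form $T=\theta_\phi$ is K\"ahler and $T^N$ is a constant multiple of $\mu$. The constant equals $\int\langle T^N\rangle=\vol(\alpha)$. Finally, \eqref{eq-growth} is the limit of \eqref{C2}.
\end{proof}

\subsection{The Bochner principle}

Let $\nu:Y\to X$ be a bimeromorphic morphism onto a compact complex manifold with a nowhere vanishing holomorphic $N$-form $\Phi$. Take $s:=\nu^*\Phi$, with the metric on $K_Y$ normalized so that $\mu=|s|^2\beta^N$ is a constant multiple of $\nu^*(\Phi\wedge\bar\Phi)$. The divisor $E$ of $s$ is the divisor of the Jacobian of $\nu$.

Let $\alpha$ be a big class on $Y$ which is a pullback from $X$. Let $U$ and $T$ be as in Proposition \ref{growth}. Then $T$ is a Ricci-flat K\"ahler metric on $U$, which we also regard as a Zariski open subset of $X$.

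Bochner principles for singular K\"ahler spaces and for Moishezon manifolds are proved in \cite{CGGN} and \cite{BCDG}. We need the following version.

\begin{proposition}\label{bochner}
Every holomorphic form on $X$ is parallel on $(U,T)$. Conversely, every parallel $(p,0)$-form on $(U,T)$ extends to a holomorphic form on $X$.
\end{proposition}

\begin{proof}
Put $v:=\vol(\alpha)$ and $R:=\langle\alpha^{N-1}\rangle$. The class $R$ is represented by the extension by zero of $T^{N-1}|_U$. For a quasi-plurisubharmonic function $\psi$ which is smooth on $U$, the measure $dd^c\psi\wedge T^{N-1}$ has finite total variation on $U$. We set
\[
F(\psi):=-\int_Udd^c\psi\wedge T^{N-1}.
\]

\step1 We show that $F(\log|s|^2)=0$. Let $t\geq0$. Pushing a positive current in $\alpha+t[E]$ forward to $X$ and pulling it back gives a positive current in $\alpha$, which is unchanged outside $E$. Hence $\vol(\alpha+t[E])=v$. By Theorem \ref{known} (c), $[E]\cdot R=0$. On $U$, the form $-dd^c\log|s|^2$ is the restriction of a smooth form representing a multiple of $[E]$, and the claim follows.

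\step2 We construct $\eps$-barriers $\psi_\eps$ with $F(\psi_\eps)\leq o(\eps)$. Let $\psi_0$ be a barrier on $U$. For small $\eps$ it is also a barrier for the form $\theta-\eps\beta$. So Proposition \ref{growth} gives a positive current $T_\eps=\theta-\eps\beta+dd^c\phi_\eps$, with $\phi_\eps\leq0$, which is K\"ahler on $U$ and satisfies
\[
T_\eps^N=v_\eps\,\mu,\qquad v_\eps:=\vol(\alpha-\eps[\beta]).
\]
The function $\psi_\eps:=(1-\eps^2)\phi_\eps+\eps^2\psi_0$ satisfies $\theta_{\psi_\eps}-\eps\beta\geq(1-\eps^2)T_\eps$, so it is an $\eps$-barrier. By the inequality of means, $T_\eps\wedge T^{N-1}\geq v_\eps^{1/N}v^{1-1/N}\mu$ on $U$. Hence
\[
F(\psi_\eps)\leq(\alpha-\eps[\beta])\cdot R-(1-\eps^2)\,v_\eps^{1/N}v^{1-1/N}.
\]
By Theorem \ref{known} (c), both terms on the right equal $v-\eps[\beta]\cdot R+o(\eps)$.

\step3 Let $\tau$ be a holomorphic $p$-form on $X$, and put $w:=\log(1+|\tau|_T^2)$. Denote the Levi-Civita connection of $T$ by $D$. Bochner's formula gives $\tr_Tdd^c|\tau|^2=|D\tau|^2$, and therefore
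\begin{equation}\label{subh}
\tr_Tdd^cw\geq\frac{|D\tau|^2}{(1+|\tau|^2)^2}.
\end{equation}
Since $T^N=v|s|^2\beta^N$, we have $|\tau|_T^2\leq C(\tr_\beta T)^{N-p}|s|^{-2}$. By \eqref{eq-growth}, the function
\[
W:=w+\frac{NB+1}\eps\,\psi_\eps+\log|s|^2
\]
tends to $-\infty$ along $Y\setminus U$. For a regular value $t$ of $W$, the set $\{W\geq t\}$ is compact in $U$, and Stokes' theorem gives $\int_{\{W>t\}}dd^cW\wedge T^{N-1}\leq0$. Let $t\to-\infty$, using monotone convergence for the term with $w$. By Steps 1 and 2,
\[
\int_Udd^cw\wedge T^{N-1}\leq\frac{NB+1}\eps\,F(\psi_\eps)\leq o(1)\qquad(\eps\to0).
\]
Now \eqref{subh} shows that $D\tau=0$.

\step4 A parallel $(p,0)$-form $\xi$ is holomorphic on $U$ and has constant $T$-norm. Hence
\[
\int_U|\xi|^2_\beta\,\beta^N\leq C\int_UT^p\wedge\beta^{N-p}<\infty .
\]
A square integrable holomorphic form extends across an analytic subset, so $\xi$ extends to $Y$. It descends to $X$ by Hartogs' theorem, because $\nu(E)$ has codimension at least two.
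\end{proof}

\section{Classes of maximal volume}\label{sec-main}

We return to the setting of Section \ref{sec-C}. For $\alpha\in H^{1,1}(M,\R)$ we put $\vol(\alpha):=\vol(\nu^*\alpha)$, and call $\alpha$ big if $\nu^*\alpha$ is big. Big classes exist: the pullback of the current $\nu_*\beta$ dominates $\beta$. A big class on $M$ contains a closed positive current, obtained by pushing forward from $Y$.

\subsection{An upper bound for the volume}

\begin{proposition}\label{upper}
Every big class $\alpha$ satisfies $\vol(\alpha)\leq|\Pf\sigma_\alpha|^2$. If equality holds for some big $\alpha$, then $(I,J,K)$ is hyperk\"ahler.
\end{proposition}

\begin{proof}
Write $\sigma:=\sigma_\alpha$, and choose $\theta\in\alpha$ with $q\theta=\re_J\sigma$ (Proposition \ref{sigma}). On the open set $M_+:=\{\theta>0\}$, the form $\re_J\sigma$ is positive. By Lemma \ref{linear} (i) and (ii),
\begin{equation}\label{chain}
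\det\theta\leq\Pf(\re_J\sigma)^2\leq|\Pf\sigma|^2\quad\text{on }M_+ .
\end{equation}
Apply Theorem \ref{known} (b) to $\nu^*\theta$. Since $\Pf\sigma$ is constant and $\mu$ has mass one,
\[
\vol(\alpha)\leq\int_{M_+}\det\theta\cdot\mu\leq|\Pf\sigma|^2 .
\]

Suppose that equality holds. Then $\Pf\sigma\neq0$, the set $M_+$ has full measure, and both inequalities in \eqref{chain} are equalities on $M_+$. By Lemma \ref{linear} and continuity, on all of $M$ we have
\[
\sigma^\dagger=\sigma,\qquad\theta=r\sigma,\qquad\theta\geq0,\qquad\det\theta=|\Pf\sigma|^2>0 .
\]
Thus $\sigma$ is positive, and both $\sigma$ and $r\sigma$ are closed. By Remark \ref{trace}, the corresponding metric is hyperk\"ahler.
\end{proof}

\subsection{The bound is attained}

\begin{proposition}\label{lower}
There is a big class $\alpha$ with $\vol(\alpha)\geq|\Pf\sigma_\alpha|^2$.
\end{proposition}

\begin{proof}
Closed positive $(1,1)$-currents $S$ on $M$ with $\int S\wedge h^{N-1}=1$ form a weakly compact set. Their classes form a compact subset of the hyperplane $\{m=1\}$, which contains all big classes of mass one. Let $\alpha$ be a point of this subset where the volume is maximal, and put $v:=\vol(\alpha)>0$ and $\sigma:=\sigma_\alpha$. By homogeneity,
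\begin{equation}\label{max}
\vol(\alpha')\leq v\,m(\alpha')^N\quad\text{for all big }\alpha' .
\end{equation}
Let $T\in\nu^*\alpha$ and $U$ be given by Proposition \ref{growth}, with $s=\nu^*\Phi$. Thus $\det T=v$ on $U$.

\step1 The current $\nu_*T\in\alpha$ has no mass on $M\setminus U$. Indeed, by the Skoda--El Mir theorem and the support theorem, $\nu_*T=S+[\Delta]$. Here $S$ is the extension by zero of $T|_U$, which is closed, and $\Delta$ is an effective real divisor. Pulling $S$ back to $Y$, we see that its class has volume at least $\int_UT^N=v$. By \eqref{max}, this class has mass at least one. Hence $\Delta=0$.

\step2 We show that
\begin{equation}\label{proj}
\int_U\langle qT,\sigma\rangle_T\,\mu=\int_U|\sigma|_T^2\,\mu .
\end{equation}
Define an $(N-2,0)$-form $\xi$ on $U$ by requiring that $\tau\wedge\xi=\langle\tau,\sigma\rangle_T\,\Phi$ for all $(2,0)$-forms $\tau$. By Proposition \ref{bochner}, $\sigma$ and $\Phi$ are parallel for $T$. Hence $\xi$ is parallel too. By the same proposition, $\xi$ extends to a holomorphic, and therefore closed, form on $M$.

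By Step 1, the current $S$ belongs to $\alpha$ and has integrable coefficients. By Proposition \ref{sigma} (i) and \eqref{qd}, $qS=\sigma+\p\p_Ju$ for a distribution $u$ on $M$. Consequently
\[
\int_UqT\wedge\xi\wedge\bar\Phi=\int_MqS\wedge\xi\wedge\bar\Phi=\int_M\sigma\wedge\xi\wedge\bar\Phi,
\]
which is \eqref{proj}.

\step3 Write $r\sigma=\zeta+\bp\gamma$, and let $\eta$ be the class of $\frac12(\zeta+\bar\zeta)$, as in Proposition \ref{sigma} (iii). For small $t$, the class $\alpha+t(\eta-\alpha)$ is big and has mass one. Its volume is maximal at $t=0$. By Theorem \ref{known} (c),
\[
\nu^*\eta\cdot\langle(\nu^*\alpha)^{N-1}\rangle=\nu^*\alpha\cdot\langle(\nu^*\alpha)^{N-1}\rangle=v .
\]
The current $\langle T^{N-1}\rangle$ on $Y$ is closed, so it vanishes on $\nu^*\bp\gamma$. Using Lemma \ref{linear} (iv), then \eqref{proj}, then Lemma \ref{linear} (iii), we obtain
\begin{align*}
v&=\re\int_Ur\sigma\wedge T^{N-1}=\frac vn\re\int_U\langle\sigma,qT\rangle_T\,\mu\\
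&=\frac vn\int_U|\sigma|_T^2\,\mu\ \geq\ v\left(\frac{|\Pf\sigma|^2}{v}\right)^{1/n}.
\end{align*}
Therefore $v\geq|\Pf\sigma|^2$.
\end{proof}

\subsection{Hypercomplex manifolds of class $\mathcal C$ are hyperk\"ahler}\label{sub-end}

\begin{proof}[Proof of Theorem \ref{main}]
The class found in Proposition \ref{lower} gives equality in Proposition \ref{upper}. Hence $(I,J,K)$ is hyperk\"ahler.
\end{proof}

\begin{corollary}
If a compact hypercomplex manifold of real dimension $4n$ is not hyperk\"ahler, then the algebraic dimension of $(M,I)$ is at most $2n-1$. This bound is sharp.
\end{corollary}

\begin{proof}
Moishezon manifolds are of class $\mathcal C$. The quaternionic Hopf manifold $(\HH^n\setminus0)/2^{\Z}$ has $b_1=1$, and it maps holomorphically onto $\C P^{2n-1}$.
\end{proof}

\section{Deformations and examples}

\subsection{Deformations in the large}\label{sub-def}

Catanese proved that a deformation in the large of a complex torus is a complex torus (\cite{Cat}). We use the following generalization; it plays no role in the proof of Theorem \ref{main}.

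\begin{theorem}\label{LiuShen}
Consider a proper holomorphic submersion with connected fibres over a connected complex manifold. If one fibre is K\"ahler and has vanishing real first Chern class, then all fibres are of class $\mathcal C$.
\end{theorem}

\noindent{\bf Proof:} \cite[Theorem 1]{LS}. \qed

\begin{proof}[Proof of Theorem \ref{deform}]
(i) A positive $(N,0)$-form trivializes the canonical bundle of $(M,I)$ smoothly. Hence all fibres have $c_1=0$, and the claim follows from Theorems \ref{LiuShen} and \ref{main}.

(ii) Let $(I_t,J_t,K_t)$, $t\in[0,1]$, be the path, and let $Z$ be the set of those $t$ for which it is hyperk\"ahler. Small deformations of K\"ahler manifolds are K\"ahler, so $Z$ is open by Theorem \ref{main}.

Let $t_0$ lie in the closure of $Z$. Choose a representative of the Kuranishi space of $(M,I_{t_0})$ whose irreducible components all contain the origin. For $t\in Z$ close to $t_0$, the K\"ahler manifold $(M,I_t)$ is the fibre of the Kuranishi family over a point of one of these components. Pull the family back to a resolution of this component and apply (i). We get $t_0\in Z$. Hence $Z=[0,1]$.
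\end{proof}

\subsection{Hypercomplex manifolds satisfying the $\p\bp$-lemma}\label{sub-ex}

The complex manifolds used below are solvmanifolds of Nakamura type, whose Hodge theory was worked out by Kasuya (\cite{Ka}). Hypercomplex structures on such solvmanifolds are studied in \cite{AB}. We give the short verification.

\begin{proof}[Proof of Theorem \ref{example}]
Let $I,J,K$ act on quaternionic vector spaces by left multiplication by $\mathbf i,\mathbf j,\mathbf k$. Choose $A\in SL(2,\Z)$ with eigenvalues $e^{\pm a}$, $a>0$, and choose $t>0$ with $ta\notin\pi\mathbb Q$. The matrix $A$ acts on the hypercomplex torus
\[
F:=\HH^2/(\Z+\Z\mathbf i+\Z\mathbf j+\Z\mathbf k)^2 .
\]
Let $\Lambda\subset\HH^{n-2}$ be the product of $n-2$ copies of $\Z+\Z t\mathbf i+\Z\mathbf j+\Z\mathbf k$. For $\lambda\in\Lambda$, let $d(\lambda)\in\Z$ be the real part of its first coordinate. Put
\[
M:=(\HH^{n-2}\times F)/\Lambda,\qquad\lambda\cdot(x,y):=(x+\lambda,\,A^{d(\lambda)}y).
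\]
This is a compact hypercomplex manifold. Its Obata connection is flat, and the holonomy is generated by an element with eigenvalue $e^a$. Hence $M$ is not hyperk\"ahler.

Consider the projection of $(M,I)$ to the complex torus $Q:=\HH^{n-2}/\Lambda$. Let $\mathcal L$ be the flat line bundle on $Q$ with monodromy $e^{a\,d(\lambda)}$. Suppose that $\mathcal L^k$ is holomorphically trivial. Then $e^{ka\,d(\lambda)}=e^{\ell(\lambda)}$ for some complex linear form $\ell$. Evaluating on $1$ and on $t\mathbf i$ in the first coordinate gives
\[
\ell(1)\in ka+2\pi\ii\Z,\qquad t\,\ell(1)\in2\pi\Z .
\]
So $kta\in2\pi\Z$, and $k=0$. For $k\neq0$, the bundle $\mathcal L^k$ is thus a non-trivial element of $\operatorname{Pic}^0(Q)$, and all its cohomology groups vanish.

By the Leray spectral sequence, the Dolbeault cohomology of $(M,I)$ is computed by the subcomplex of forms invariant under translations along the fibres. After diagonalizing $A$, this subcomplex becomes a direct sum of Dolbeault complexes of $Q$ with values in powers of $\mathcal L$. Only the summands with $k=0$ contribute, and their cohomology is given by forms with constant coefficients. Therefore the $\nabla$-parallel forms on $M$ map isomorphically onto its Dolbeault cohomology.

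Parallel forms are closed, and they form a bigraded space stable under conjugation. So the Fr\"olicher spectral sequence degenerates at $E_1$, and the Hodge filtration is opposite to its conjugate. By \cite[5.21]{DGMS}, this is equivalent to the $\p\bp$-lemma.
\end{proof}

\end{document}
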